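\documentclass[11pt]{amsart}
\usepackage[text={14.5cm,22.8cm},centering]{geometry}
\usepackage{amssymb,esint,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\emph{\underline{Step #1.}}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Stokes resolvent in Lipschitz domains]{The Stokes resolvent problem in Lipschitz domains for non localized data: the sharp range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Stokes resolvent estimate of Maekawa, Miura and Prange in $L^q_{uloc,\sigma}$ from the half-space to the region above an arbitrary Lipschitz graph in $\R^d$, and we find exactly the exponents for which it holds in all such domains. They are $\frac43\le q\le\infty$ for $d=2$, $\frac32\le q\le\infty$ for $d=3$, and $\max(\frac32,\frac{2d}{d+3})\le q\le\frac{2d}{d-3}$ for $d\ge4$. In the last case the resolvent parameter has to stay away from zero. The same range is shown to be the exact one for the $L^q$ resolvent estimate in bounded Lipschitz domains when $d\ge4$, which settles a question left open by Shen. The sharpness rests on a construction of unbounded finite energy solutions of the Stokes system in Lipschitz domains, in every dimension $d\ge4$.
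\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the resolvent problem
\begin{equation}\label{e.res}
\left\{\begin{aligned}
&\lambda u-\Delta u+\nabla p=f+\nabla\cdot F,\quad\nabla\cdot u=0&&\mbox{in }\Omega,\\
&u=0&&\mbox{on }\partial\Omega,
\end{aligned}\right.
\end{equation}
where $f$ is solenoidal and $\lambda\in S_{\pi-\ep}=\{\lambda\ne0:|\arg\lambda|\le\pi-\ep\}$. For $\Omega=\R^d_+$, $F=0$ and $1<q\le\infty$, Maekawa, Miura and Prange \cite[Theorem 1]{MMP} proved
\begin{equation}\label{e.basic}
|\lambda|\,\|u\|_{L^q_{uloc}}\le C\|f\|_{L^q_{uloc}}
\end{equation}
by estimating explicit kernels. We have two aims. The first is to prove \eqref{e.basic} in every \emph{graph domain}
\[
\Omega=\{(x',x_d)\in\R^d:\ x_d>\psi(x')\},\qquad\|\nabla\psi\|_\infty\le M,\quad d\ge2,
\]
with no restriction on $M$. The second is to show that the exact range of $q$ in this class of domains is
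\[
I_2=[\tfrac43,\infty],\qquad I_3=[\tfrac32,\infty],\qquad I_d=\Big[\max\Big(\frac32,\frac{2d}{d+3}\Big),\frac{2d}{d-3}\Big]\quad(d\ge4).
\]

\subsection{Outline of our results}

Two regularity exponents $\alpha\in(0,1)$ and $\beta\in(\frac1{2d},\frac12)$, which depend only on $d$ and $M$, are fixed in Section \ref{s.exp}. One has $\alpha>\frac12$ if $d=2$, and $(\alpha,\beta)$ may be taken as close to $(1,\frac12)$ as we wish if $M$ is small. We call $q\in(1,\infty]$ \emph{admissible} if
\begin{equation}\label{e.adm}
\frac1q<\frac{2-\alpha}{3-2\alpha}\qquad\mbox{and}\qquad\Big|\frac1q-\frac12\Big|<\beta+\frac1d .
\end{equation}
Whatever $M$ is, the admissible exponents form a neighborhood of $I_d$. Any given $q\in(1,\infty]$ is admissible for small $M$, so that \eqref{e.basic} in the half-space is a special case of what follows.

\subsubsection*{Resolvent estimates}

\begin{theorem}\label{t.res}
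Let $\Omega$ be a graph domain, $q$ admissible, $\lambda\in S_{\pi-\ep}$, $f\in L^q_{uloc,\sigma}(\Omega)$ and $F=0$. Then \eqref{e.res} has a unique solution $(u,\nabla p)$ in the sense of Section \ref{s.sol}. We write $u=R(\lambda)f$. If $m$ is admissible and $0\le\frac1q-\frac1m<\frac2d$, then
\begin{equation}\label{e.mixed}
\|u\|_{L^m_{uloc}}\le C|\lambda|^{-1}\big(1+|\lambda|^{\frac d2(\frac1q-\frac1m)}\big)\|f\|_{L^q_{uloc}}
\end{equation}
for $|\lambda|\ge1$. If $\infty$ is admissible, in particular if $d\le3$, then \eqref{e.mixed} holds for all $\lambda\in S_{\pi-\ep}$. Moreover, for $|\lambda|\ge1$, $|\frac1s-\frac12|<\beta$, $0\le\frac1q-\frac1s<\frac1d$ and $R\ge1$,
\begin{gather}
\|\nabla u\|_{L^s_{uloc}}\le C|\lambda|^{-\frac12+\frac d2(\frac1q-\frac1s)}\|f\|_{L^q_{uloc}},\label{e.grad}\\
\sup_x\inf_{c}R^{-d}\int_{\Omega\cap B(x,R)}|p-c|\le C|\lambda|^{-\frac{1-\sigma}2}\log(2R)\|f\|_{L^q_{uloc}}.\label{e.press}
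\end{gather}
The constants $C$ and $\sigma\in(0,1)$ depend only on $d$, $M$, $\ep$ and the exponents.
\end{theorem}

The half-space theorem also bounds $\nabla^2u$ and $\nabla p$ in $L^q_{uloc}$. Reentrant corners rule out such bounds in general, and we do not discuss them.

\subsubsection*{Semigroup and data in divergence form}
Let $e^{-t\mathbf A}\mathbb P\nabla\cdot F$ denote the Dunford integral of the solution of \eqref{e.res} with $f=0$.

\begin{theorem}\label{t.semi}
Let $\Omega$ be a graph domain and $q$ admissible. Then $R(\lambda)=(\lambda+\mathbf A)^{-1}$, where $-\mathbf A$ generates an analytic semigroup (not required to be strongly continuous) in $L^q_{uloc,\sigma}(\Omega)$. It is bounded if $\infty$ is admissible. If $\frac1q<\frac12+\beta$, $m$ is admissible and $0\le\frac1q-\frac1m<\frac1d$, then
\[
\|e^{-t\mathbf A}\mathbb P\nabla\cdot F\|_{L^m_{uloc}}\le Ct^{-\frac12-\frac d2(\frac1q-\frac1m)}\|F\|_{L^q_{uloc}},\qquad0<t\le1.
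\]
\end{theorem}

\subsubsection*{Bounded domains}

\begin{theorem}\label{t.bdd}
Let $\Omega\subset\R^d$, $d\ge4$, be a bounded Lipschitz domain. For all $q$ in a neighborhood of $I_d$, all $\lambda\in S_{\pi-\ep}$ and all solenoidal $f\in L^q\cap L^2$, the energy solution of \eqref{e.res} with $F=0$ satisfies $|\lambda|\|u\|_{L^q(\Omega)}\le C(\Omega,q,\ep)\|f\|_{L^q(\Omega)}$.
\end{theorem}

\subsubsection*{Sharpness}

\begin{theorem}\label{t.sharp}
Let $1\le q\le\infty$.

\noindent{\rm(i)} If $q\notin I_d$, there is a graph domain in which \eqref{e.basic} does not hold uniformly for $\lambda\ge1$ and bounded solenoidal $f$.

\noindent{\rm(ii)} If $d\ge4$, there is a graph domain in which \eqref{e.basic} does not hold uniformly for $0<\lambda\le1$ and bounded solenoidal $f$, whatever $q$ is.

\noindent{\rm(iii)} If $d\ge4$ and $|\frac1q-\frac12|>\frac3{2d}$, there is a bounded Lipschitz domain in which, for each $\lambda\in S_{\pi-\ep}\cup\{0\}$, the map $f\mapsto u$ on $C^\infty_{0,\sigma}(\Omega)$ is unbounded for the $L^q$ norm.
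\end{theorem}

Behind this theorem lies a fact about the stationary system.

\begin{theorem}\label{t.sing}
Let $d\ge4$ and $\nu>0$. There are a graph domain $\Omega$ with $0\in\partial\Omega$ and an $H^1$ solution of $-\Delta u+\nabla p=0$, $\nabla\cdot u=0$ in $\Omega\cap B(0,1)$, vanishing on $\partial\Omega\cap B(0,1)$, such that for some $c>0$
\[
\Big(\fint_{\Omega\cap B(0,r)}|u|^2\Big)^{1/2}\ge c\,r^{-\frac{d-3}2+\nu},\qquad0<r<1.
\]
\end{theorem}

\subsection{Comparison to other works}

\subsubsection*{Nondecaying data}
The theory in $L^\infty$ started in the half-space \cite{DHP} and was carried over to smooth domains in \cite{AG,AGH}. Geng and Shen \cite{GS} treated bounded and exterior $C^1$ domains and planar Lipschitz domains, and noted that their method applies to graph domains as well. From \cite{AGH,GS,Sh26} we borrow the strategy of localizing the equation and absorbing the pressure through its Neumann problem. We localize only the energy inequality. Hence our estimate at scales above $|\lambda|^{-1/2}$ needs no regularity theory for the Stokes system, and it works in every dimension. The gain it produces corresponds to the $|\lambda|^{-1/4}$ decay of the pressure studied in \cite{To}.

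\subsubsection*{Bounded Lipschitz domains}
Shen \cite{Sh12} proved the $L^q$ resolvent estimate for $d\ge3$ in a neighborhood of $|\frac1q-\frac12|\le\frac1{2d}$; see \cite{GT} for $d=2$. The ranges $I_2$ and $I_3$ were reached in \cite{GS,Sh26}. It is also shown in \cite{Sh26} that the estimate can fail for $q<\frac32$ if $d\ge3$, and for $q<\frac43$ if $d=2$. That paper records the range of \cite{Sh12} as the best known for $d\ge4$, and the sharp range as an open question. Theorem \ref{t.bdd} raises the upper exponent from $\frac{2d}{d-1}$ to $\frac{2d}{d-3}$. Together with Theorem \ref{t.sharp}(iii) and Shen's examples below $\frac32$, it shows that the answer is $I_d$.

\subsubsection*{Unbounded solutions}
A single conical point does not destroy boundedness for the Stokes system, in any dimension \cite{DM}. This was regarded in \cite{MS} as evidence that Lipschitz domains behave in the same way. Theorem \ref{t.sing} shows that they do not. For other elliptic operators, singular solutions in cones go back to Maz'ya, Nazarov and Plamenevskii; see the survey \cite{BM}. The closest construction to ours is that of Li \cite{Li}, who obtains unbounded solutions of polyharmonic Dirichlet problems in high dimensions from a capacitary potential that exceeds $2$ at a point. We too start from an obstacle whose potential is large at a point. Our mechanism relies on incompressibility, and it nearly attains the bound given by the energy.

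\subsection{Overview of the paper}
Section \ref{s.pre} fixes the setting. The pressure is estimated in Section \ref{s.press}, and Theorems \ref{t.res}--\ref{t.bdd} are proved in Section \ref{s.res}. The obstacle is built in Section \ref{s.amp}. Section \ref{s.sing} contains the proofs of Theorem \ref{t.sing} and Theorem \ref{t.sharp}, except for the endpoints $\frac43$ and $\frac32$, which are treated in Appendix \ref{s.app}.

\section{Preliminaries}\label{s.pre}

\subsection{Notations}
Functions on $\Omega$ are extended by zero, and $\delta(x)=\dist(x,\R^d\setminus\Omega)$. A field $f$ is solenoidal (subscript $\sigma$) if $\int_\Omega f\cdot\nabla\zeta=0$ for all $\zeta\in C_0^\infty(\R^d)$. We set
\[
\av f_{s,r}(x)=r^{-d/s}\|f\|_{L^s(B(x,r))},\qquad\osc_rw(x)=\inf_cr^{-d}\int_{\Omega\cap B(x,r)}|w-c|,
\]
and, for given $q$ and $1\le L<\infty$,
\[
\|f\|_{q,L}=\sup_x\|f\|_{L^q(B(x,L))},\qquad\|f\|_{X(s)}=\|\av f_{s,1}\|_{q,L}.
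\]
The norm of $L^q_{uloc}$ is $\|\cdot\|_{q,1}$. \emph{No constant below depends on $L$.} Replacing the radius $1$ in $X(s)$ by another fixed radius, or balls by lattice cubes, gives an equivalent norm. Fubini's theorem and the inclusion $\ell^q\subset\ell^m$ give
\begin{equation}\label{e.norms}
\|\av f_{q,r}\|_{q,L}\simeq\|f\|_{q,L}\quad(r\le CL),\qquad\|f\|_{m,L}\le C\|f\|_{X(m)}\quad(m\ge q).
\end{equation}

In Sections \ref{s.pre}--\ref{s.res}, $\Omega$ is either a graph domain or a large dilate of a fixed bounded Lipschitz domain. In the second case $L$ is a power of $2$ in $[\diam\Omega,2\diam\Omega]$, all radii are at most $CL$, and constants do not depend on the dilation.

If $B(x,r)$ meets $\Omega$, there is a Lipschitz domain $D(x,r)$, called a patch, with $\Omega\cap B(x,r)\subset D(x,r)\subset\Omega\cap B(x,Ar)$. Here $A$ and the Lipschitz character of $r^{-1}D(x,r)$ are uniformly bounded. On patches we use freely the inequalities of Poincar\'e and Sobolev, Bogovski\u\i's right inverse of the divergence, and the Ne\v cas inequality $\|p-\fint p\|_{L^s}\le C\|\nabla p\|_{W^{-1,s}}$.

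In a graph domain we assume $\psi(0)=0$ and put
\[
Z_R=\{|x'|<R,\ \psi(x')<x_d<(2M+2)R\}.
\]
Let $\eta_R=\eta_1(\cdot/R)$ be a cut-off equal to $1$ on $Z_R$ and to $0$ on $\Omega\setminus Z_{2R}$. The \emph{truncation} of a solenoidal field $f$ is the solenoidal field $f^R=\eta_Rf-b$, where $b$ is Bogovski\u\i's solution of $\nabla\cdot b=f\cdot\nabla\eta_R$ in $Z_{2R}\setminus\overline{Z_R}$. It equals $f$ in $Z_R$. The $W^{1,2d}$ bound for $b$ gives $\|f^R\|_\infty\le C\|f\|_\infty$.

\subsection{The exponents $\alpha$ and $\beta$}\label{s.exp}
We say that $h\in H^1(\Omega\cap B)$ is a Neumann solution with source $g$ in the ball $B$ if $\int_\Omega\nabla h\cdot\nabla\zeta=\int_\Omega g\zeta$ for all $\zeta\in C_0^\infty(B)$. After flattening and reflection, the De Giorgi--Nash theorem gives $\alpha\in(0,1)$ such that, for $B=B(x,r)$ and $0<t\le r$,
\begin{gather}
\av{\nabla h}_{2,t}(x)\le C(r/t)^{1-\alpha}\big(\av{\nabla h}_{2,r}(x)+r\|g\|_\infty\big),\label{e.dg}\\
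r\av{\nabla h}_{2,r/2}(x)\le C\osc_rh(x)\qquad\mbox{if }g=0.\label{e.cac}
\end{gather}
For small $M$ the flattened coefficients are close to the identity, so $\alpha$ can be taken close to $1$. If $d=2$ and $g=0$, the harmonic conjugate of $h$ is constant on the boundary, and a barrier in a sector of opening less than $2\pi$ gives a H\"older exponent above $\frac12$. Thus we can take $\alpha>\frac12$ for $d=2$.

We also use the following known result. There is $\beta\in(\frac1{2d},\frac12)$ such that, for $s$ in
\[
\mathcal J=\{s:\ |\tfrac1s-\tfrac12|<\beta\}
\]
and every patch $D$ of unit size,
\begin{equation}\label{e.iso}
(u,p)\mapsto(-\Delta u+\nabla p,\nabla\cdot u):\ W_0^{1,s}(D)\times L_0^s(D)\to W^{-1,s}(D)\times L_0^s(D)
\end{equation}
is an isomorphism, with uniform bounds. Here $L^s_0$ means zero average. See \cite{BS,MW,GK}, and \cite[Lemma 2.2]{Sh26} for the dependence on $M$ alone. For small $M$, choose as boundary patches the images of a fixed smooth domain under $x\mapsto(x',x_d+\psi(x'))$. Then \eqref{e.iso} is an $O(M)$ perturbation of the smooth case, so $\beta$ can be taken close to $\frac12$.

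\subsection{Notion of solutions}\label{s.sol}
A solution of \eqref{e.res} is a distributional solution $(u,p)\in W^{1,s}_{uloc}(\Omega)\times L^s_{loc}(\overline\Omega)$, for some $s\in\mathcal J$, such that $u$ has zero trace and
\begin{equation}\label{e.growth}
\osc_Rp(0)=O(\log R)\qquad\mbox{as }R\to\infty.
\end{equation}
This condition does not depend on the center, and it excludes flows driven by a pressure at infinity. For $f,F\in L^2$, the energy solution $u\in H_0^1(\Omega)$ satisfies it, since the Ne\v cas inequality gives $\osc_Rp=O(R^{1-d/2})$.

\section{Pressure estimates}\label{s.press}

Let $q\in(1,\infty]$ satisfy the first inequality in \eqref{e.adm}, and put
\[
a=\frac1{q'}-(1-\alpha)\Big(1-\frac2{q'}\Big)_+,\qquad b=1-(1-\alpha)\Big(1-\frac2q\Big)_+.
\]
That inequality says that $a>0$. It follows that $1-a<b$: for $q<2$ we have $b=1$, and for $q\ge2$ we have $1-a=\frac1q<b$. We fix $\sigma\in(1-a,b)$ and define
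\[
\Pi(w)=L^{\frac dq-\sigma}\sup_{R\ge L}\frac{\|\osc_Rw\|_\infty}{\log(2R/L)}.
\]
By H\"older's inequality, $\Pi(w)\le C\|w\|_{X(1)}$.

\begin{proposition}\label{p.press}
Let $0<\ell\le1$, and let $E$ and $V=\nabla\cdot E$ belong to $L^2_{uloc}(\Omega)$. Let $w\in H^1_{loc}(\overline\Omega)$ satisfy \eqref{e.growth}, with $\nabla w-V$ solenoidal. Set $G=|E|+\ell|V|$ and $N=\ell^{-1/2}\|G\|_{X(2)}$. Then
\[
\Pi(w)\le CN,\qquad\|\osc_Rw\|_{q,L}\le CR^\sigma N\quad(R\ge1),
\]
with $C$ independent of $\ell$.
\end{proposition}

We need two lemmas. The first is a Rellich-type bound, proved by a domain variation in the manner of \cite{Sa}.

\begin{lemma}\label{l.layer}
If $h$ is a Neumann solution with source $g$ in $B(x,2r)$, then for $0<t\le r$
\[
\int_{B(x,r)\cap\{0<\delta<t\}}|\nabla h|^2\le C\frac tr\int_{\Omega\cap B(x,2r)}\big(|\nabla h|^2+r^2|g|^2\big).
\]
\end{lemma}

\begin{proof}
By covering and scaling, we may assume that $\Omega$ is a graph domain, $r=1$, $h$ is real and $t$ is small. Let $\Phi(y)=y+t\eta(y)e_d$, where $0\le\eta\in C_0^\infty(B(x,2))$ is a large constant on $B(x,\frac32)$. Then $\Phi$ maps $D=\Omega\cap B(x,2)$ into itself, and its image misses the layer in the statement. Since $h$ minimizes $\int_D\frac12|\nabla h|^2-gh$ under perturbations supported in the ball,
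\begin{align*}
\int_D|\nabla h|^2&\le\int_D|\nabla(h\circ\Phi)|^2+2\int_Dg\,(h-h\circ\Phi)\\
&\le(1+Ct)\int_{\Phi(D)}|\nabla h|^2+Ct\|g\|_{L^2(D)}\|\nabla h\|_{L^2(D)}.
\end{align*}
Subtracting $\int_{\Phi(D)}|\nabla h|^2$ gives the claim.
\end{proof}

In the rest of this section we may assume that $L$ and the radii $R$, $\rho$ are powers of $2$. Let $[G]$ be the function equal to $\|G\|_{L^2(Q)}$ on each unit lattice cube $Q$. Given $x$ and $\rho\ge1$, let $\eta$ be a standard cut-off between $B(x,\rho)$ and $B(x,2\rho)$. Let $\nabla v$ be the orthogonal projection of $\eta V$ onto the gradients in $L^2(\Omega)$.

\begin{lemma}\label{l.local}
We have $\osc_\rho v(x)\le C\ell^{-1/2}\rho^\sigma\av{[G]}_{q,C\rho}(x)$. If $\rho\ge L$, we also have $\osc_\rho v(x)\le CL^{\sigma-d/q}\log(2\rho/L)N$.
\end{lemma}

\begin{proof}
\step1 By duality, it suffices to bound $\rho^{-d}|\int vg|$, where $g$ is supported in $\Omega\cap B(x,\rho)$, $|g|\le1$ and $\int g=0$. Let $h$ be the finite energy Neumann solution in $\Omega$ with source $g$. Then $\|\nabla h\|_2\le C\rho^{1+d/2}$ and $\int vg=\int\eta V\cdot\nabla h$. Split this integral with $\theta=\min(1,(\delta/\ell-1)_+)$ and $1-\theta$, and integrate by parts in the first piece. This gives
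\begin{equation}\label{e.dual}
\Big|\int vg\Big|\le C\int_{B(x,C\rho)}[G][W],\quad W=\big(\ell^{-1}1_{\{\delta\le2\ell\}}+\rho^{-1}\big)|\nabla h|+1_{\{\delta>\ell\}}|\nabla^2h|.
\end{equation}
For a dyadic cube $Q$ of side $t\in[1,\rho]$, let $\mu(Q)=t+(t^{-d}\int_{Q^*}|\nabla h|^2)^{1/2}$. Here $Q^*$ is a fixed dilate of $Q$, which may grow from one estimate to the next. If $t\le2$ or $3Q\subset\Omega$, then
\begin{equation}\label{e.cube}
\Big(\fint_Q[W]^{q'}\Big)^{1/q'}\le C\ell^{-1/2}t^{-1}\mu(Q).
\end{equation}
For $t\ge4$ this is the interior Calder\'on--Zygmund estimate. For $t\le2$, Lemma \ref{l.layer} gives $\int_{Q\cap\{\delta\le2\ell\}}|\nabla h|^2\le C\ell\mu(Q)^2$. Combined with the interior $H^2$ estimate, it also gives $\int_{Q\cap\{\tau<\delta\le2\tau\}}|\nabla^2h|^2\le C\tau^{-1}\mu(Q)^2$ for $\ell\le\tau\le1$. We sum over dyadic $\tau$, and note that $\{\delta>1\}$ contributes at most $C\mu(Q)^2$.

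\step2 Let $P$ be a dyadic cube of side $r\in[1,\rho]$. Cover $P\cap\Omega$ by the maximal dyadic cubes $Q\subset P$ of side at least $1$ with $3Q\subset\Omega$, and by the remaining unit cubes meeting $\Omega$. The cubes of side $t<r$ lie within distance $Ct$ of $\partial\Omega$. Hence, by Lemma \ref{l.layer} and \eqref{e.dg}, the cubes of a given side $t$ satisfy
\begin{equation}\label{e.count}
\sum|Q|\le C\frac tr|P|,\quad\sum|Q|\mu(Q)^2\le C\frac tr|P|\mu(P)^2,\quad\mu(Q)\le C\Big(\frac rt\Big)^{1-\alpha}\mu(P).
\end{equation}
These imply $\sum|Q|\mu(Q)^{q'}\le C|P|(t/r)^{aq'}\mu(P)^{q'}$. Summing \eqref{e.cube} over the cubes and then over dyadic $t$, we get
\begin{equation}\label{e.big}
\Big(\fint_P[W]^{q'}\Big)^{1/q'}\le C\ell^{-1/2}\mu(P)\sum_{1\le t\le r}t^{-1}(t/r)^a\le C\ell^{-1/2}r^{\sigma-1}\mu(P).
\end{equation}
For $r=\rho$ we have $\mu(P)\le C\rho$. The first assertion now follows from \eqref{e.dual} and H\"older's inequality.

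\step3 Let $\rho\ge L$. Decompose the cubes of side $\rho$ meeting $B(x,C\rho)$ as in Step 2, but stop at side $L$. On each resulting cube the $L^q$ average of $[G]$ is at most $CL^{-d/q}\|G\|_{X(2)}$. As in \eqref{e.count}, the cubes of side $t$ satisfy $\rho^{-d}\sum|Q|\mu(Q)\le Ct$. Use \eqref{e.big} on the cubes of side $L$ and \eqref{e.cube} on the larger ones. Then $\rho^{-d}|\int vg|\le CL^{-d/q}N(L^\sigma+\log(\rho/L))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.press}]
We run a Campanato iteration. Let $\rho=KR$ with $K$ large. The function $h=w-v$ is a Neumann solution without source in $B(x,\rho)$, and $\osc_Rh\le CR\av{\nabla h}_{2,AR}$. By \eqref{e.dg} and \eqref{e.cac}, the supremum of $\osc_Rh$ on $B(x,\rho/8)$ is at most $CK^{-\alpha}\osc_\rho h(x)$. By Fubini's theorem and \eqref{e.cac}, its $L^2$ average there is at most $CK^{-1}\osc_\rho h(x)$. Interpolating, and adding $v$ back, we find
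\begin{align}
\osc_Rw(x)&\le CK^{-\alpha}\osc_{KR}w(x)+CK^d\osc_\rho v(x),\label{e.it1}\\
\av{\osc_Rw}_{q,\rho/8}(x)&\le CK^{-b}\osc_{KR}w(x)+CK^d\osc_\rho v(x),\label{e.it2}
\end{align}
with $C$ independent of $K$.

For $R\ge L$, iterate \eqref{e.it1} with $CK^{-\alpha}\le\frac12$ and use the second bound of Lemma \ref{l.local}. The remainder tends to zero by \eqref{e.growth}, and we obtain $\Pi(w)\le CN$. In a bounded domain no iteration is needed, because $w-v$ is constant once $B(x,\rho)\supset\Omega$. The bound on $\Pi(w)$ implies the second assertion for $R\ge L/K$.

For $KR\le L$, \eqref{e.it2}, \eqref{e.norms} and the first bound of Lemma \ref{l.local} give
\[
\|\osc_Rw\|_{q,L}\le CK^{-b}\|\osc_{KR}w\|_{q,L}+C_KR^\sigma N.
\]
We fix $K$ so that also $CK^{\sigma-b}\le\frac12$, and conclude by downward induction on $R$.
\end{proof}

\section{Resolvent estimates}\label{s.res}

Until Section \ref{s.proofs}, $q$ is only required to satisfy the first inequality in \eqref{e.adm}. In particular $q=\infty$ is allowed in every dimension.

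\subsection{The a priori estimate}

\begin{proposition}\label{p.apriori}
Let $|\lambda|=1$, let $f,F\in L^2_{uloc}$ with $f$ solenoidal, and let $(u,p)$ be a solution of \eqref{e.res} with $s=2$. Then
\[
\||u|+|\nabla u|\|_{X(2)}+\Pi(p)\le C\||f|+|F|\|_{X(2)}.
\]
\end{proposition}

\begin{proof}
A fixed dilation changes all these quantities by bounded factors. So we may assume instead that $|\lambda|=\ell^{-2}$, where $\ell$ is a small constant to be chosen. Put
\[
\mathcal U=\|\ell^{-1}|u|+|\nabla u|\|_{X(2)}<\infty,\qquad\mathcal D=\|\ell|f|+|F|\|_{X(2)}.
\]
Test the equation with $\eta^2\bar u$, where $\eta$ is a cut-off between $B(x,1)$ and $B(x,2)$. Since $|\lambda y+z|\ge c(|\lambda|y+z)$ for $y,z\ge0$, Young's inequality gives
\begin{equation}\label{e.energy}
\av{\ell^{-1}|u|+|\nabla u|}_{2,1}(x)\le C\av{|u|+\ell|f|+|F|}_{2,2}(x)+C\ell\inf_c\|p-c\|_{L^2(D(x,2))}.
\end{equation}

Next we smooth the pressure at scale $\ell$. Let $\{\chi_j\}$ be a standard partition of unity on $\Omega$ subordinate to balls $B(x_j,\ell)$. Let $c_j$ be the mean of $p$ on $D(x_j,\ell)$, and let $w=\sum c_j\chi_j$. Then $p-w=\sum(p-c_j)\chi_j$ and $\nabla w=\sum(c_j-p)\nabla\chi_j$. The Ne\v cas inequality therefore gives
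\begin{equation}\label{e.smooth}
\||p-w|+\ell|\nabla w|\|_{X(2)}\le C(\mathcal U+\mathcal D).
\end{equation}
Set $V=\nabla w+\lambda u-f$ and $E=\nabla u+F+(w-p)I$. Then $\nabla\cdot E=V$, and $\nabla w-V$ is solenoidal. So Proposition \ref{p.press} applies, with $N\le C\ell^{-1/2}(\mathcal U+\mathcal D)$.

By the Poincar\'e--Sobolev and H\"older inequalities, for every $\tau>0$,
\[
\inf_c\|w-c\|_{L^2(D(x,2))}\le\tau\av{\nabla w}_{2,2A}(x)+C_\tau\osc_{2A}w(x).
\]
Insert this in \eqref{e.energy}, take the norm $\|\cdot\|_{q,L}$, and use \eqref{e.smooth} and Proposition \ref{p.press}. We get
\[
\mathcal U\le C\mathcal D+C\big(\ell+\tau+C_\tau\ell^{1/2}\big)(\mathcal U+\mathcal D).
\]
Choosing $\tau$ and then $\ell$ small gives $\mathcal U\le C\mathcal D$. Finally, $\Pi(p)\le\Pi(w)+\Pi(p-w)\le C\mathcal D$.
\end{proof}

\subsection{Local regularity and existence}

\begin{lemma}\label{l.reg}
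Let $|\lambda|\le1$, $s_0,s\in\mathcal J$ and $\frac1q-\frac1s<\frac1d$. If $(u,p)\in W^{1,s_0}_{loc}(\overline\Omega)\times L^{s_0}_{loc}(\overline\Omega)$ satisfies \eqref{e.res}, then
\[
\av{|u|+|\nabla u|}_{s,1}\le C\big(\av{|u|+|\nabla u|}_{s_0,C}+\av f_{q,C}+\av F_{s,C}\big).
\]
\end{lemma}

\begin{proof}
By iteration we may assume $0<\frac1{s_0}-\frac1s<\frac1d$. Let $\eta$ be as in the last proof and let $c$ be the mean of $p$ on $D(x,2)$. The Ne\v cas inequality controls $p-c$ in $L^{s_0}$. The pair $(\eta u,\eta(p-c))$ solves the stationary Stokes system in $D(x,2)$, with divergence $u\cdot\nabla\eta\in L^s$ and force
\[
\eta(f-\lambda u+\nabla\cdot F)-2(\nabla\eta\cdot\nabla)u-u\Delta\eta+(p-c)\nabla\eta.
\]
Since $L^q$ and $L^{s_0}$ embed in $W^{-1,s}$, the claim follows from \eqref{e.iso} for $s$ and $s_0$.
\end{proof}

\begin{proposition}\label{p.exist}
Let $\Omega$ be a graph domain, $|\lambda|=1$, $s\in\mathcal J$ and $\frac1q-\frac1s<\frac1d$. For $f\in L^q_{uloc,\sigma}$ and $F\in L^s_{uloc}$, problem \eqref{e.res} has a unique solution, and
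\[
\||u|+|\nabla u|\|_{X(s)}+\Pi(p)\le C\big(\|f\|_{X(q)}+\|F\|_{X(s)}\big).
\]
\end{proposition}

\begin{proof}
A solution with zero data lies in $W^{1,2}_{uloc}$ by Lemma \ref{l.reg}, and so vanishes by Proposition \ref{p.apriori}. We turn to existence.

\step1 Let $k\in C_0^\infty(\{x_d>M|x'|\})$ have integral $1$. Then $k*f$ is supported in $\overline\Omega$, is solenoidal, and is controlled in $X(\infty)$. The Dirac mass minus $k$ is the divergence of a compactly supported field which is $O(|x|^{1-d})$. Hence $f-k*f=\nabla\cdot F_0$, with $\|F_0\|_{X(s)}\le C\|f\|_{X(q)}$ by Young's inequality. So we may assume $f\in X(\infty)$.

\step2 Suppose $s<2$, and let $s_1\in(s,2]$ with $\frac1s-\frac1{s_1}<\frac1d$. Take a partition of unity $\{\chi_j\}$ subordinate to unit balls $B(x_j,1)$. By \eqref{e.iso}, there are solenoidal $z_j\in W_0^{1,s}(D(x_j,2))$ and $p_j\in L_0^s$ such that $T_j=F+\nabla z_j-p_jI$ is divergence-free in $D(x_j,2)$. Solve $\nabla\cdot b_j=z_j\cdot\nabla\chi_j$ with $b_j\in W_0^{1,s_1}(D(x_j,2))$. Put $z=\sum(\chi_jz_j-b_j)$ and $p_z=\sum\chi_jp_j$. Then $z$ is solenoidal, $z$, $\nabla z$ and $p_z$ are controlled in $X(s)$, and
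\[
\nabla\cdot F+\Delta z-\nabla p_z=\sum T_j\nabla\chi_j+\nabla\cdot\sum(z_j\otimes\nabla\chi_j-\nabla b_j).
\]
If $B(x_j,1)\subset\Omega$, then $T_j\nabla\chi_j$ has mean zero. Otherwise we give it mean zero by extending it by a constant to $B(x_j,2)\setminus\Omega$. In both cases it is the divergence of a tensor in $W_0^{1,s}(B(x_j,2))\subset L^{s_1}$.

It remains to solve for $u-z$, whose data are $f-\lambda z$ and a tensor in $X(s_1)$. Repeating Steps 1 and 2 finitely many times, we reduce to $f\in X(\infty)$ and $F\in X(2)$.

\step3 For such data, take the energy solutions with data $f^R$ and $F1_{B(0,R)}$. Proposition \ref{p.apriori} with $q=\infty$, $L=1$ bounds them in $W^{1,2}_{uloc}$ and gives \eqref{e.growth} uniformly. A weak local limit as $R\to\infty$ is a solution. We apply Proposition \ref{p.apriori} to it with the given $q$ and $L$, and then Lemma \ref{l.reg} if $s>2$.
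\end{proof}

\subsection{Proofs of the positive results}\label{s.proofs}

\begin{proof}[Proof of Theorem \ref{t.res}]
By \eqref{e.adm} and $\frac1q-\frac1m<\frac2d$, there is $s\in\mathcal J$ with $\frac1q-\frac1d<\frac1s<\frac1m+\frac1d$. For $|\lambda|=1$, Proposition \ref{p.exist}, the Sobolev embedding and \eqref{e.norms} give
\[
\|u\|_{m,L}+\Pi(p)\le C\|f\|_{q,L}.
\]
For $s$ as in \eqref{e.grad} they give $\|\nabla u\|_{s,L}\le C\|f\|_{q,L}$. Dilation by $|\lambda|^{1/2}$ preserves $M$. It yields existence and uniqueness for all $\lambda$. With $L=|\lambda|^{1/2}$, it yields \eqref{e.mixed}--\eqref{e.press} for $|\lambda|\ge1$.

Let $\infty$ be admissible. The $L^\infty$ estimate is scale invariant, so it holds for all $\lambda$. By uniqueness $R(\lambda)$ satisfies the resolvent identity, whence
\[
R(\lambda)=\sum_{j=1}^{d}(1-\lambda)^{j-1}R(1)^j+(1-\lambda)^dR(\lambda)R(1)^d.
\]
Since $R(1)^d$ maps $L^q_{uloc,\sigma}$ into $L^\infty$, \eqref{e.mixed} follows for $|\lambda|\le1$.
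\end{proof}

\begin{proof}[Proof of Theorem \ref{t.semi}]
If $R(\lambda)f=0$, then $f=\nabla p$, and $(0,p)$ solves \eqref{e.res} for every $\lambda$. Letting $\lambda\to\infty$ in \eqref{e.press} gives $f=0$. Thus $R(\lambda)$ is an injective pseudo-resolvent, hence the resolvent of a closed operator $-\mathbf A$. The assertions on the semigroup follow from \eqref{e.mixed}.

For the last assertion, choose $s\in\mathcal J$ with $\frac1q\le\frac1s<\frac1m+\frac1d$. For $f=0$ and $|\lambda|\ge1$, Proposition \ref{p.exist} and scaling give $\|u\|_{L^m_{uloc}}\le C|\lambda|^{-\frac12+\frac d2(\frac1q-\frac1m)}\|F\|_{L^q_{uloc}}$. Integrate over the usual contour contained in $\{|\lambda|\ge1/t\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.bdd}]
Let $q\ge2$ be admissible, and take $s\in\mathcal J$ with $|\frac1s-\frac1q|<\frac1d$. If $|\lambda|$ is large, dilate so that $|\lambda|=1$. Now $L\simeq\diam\Omega$, so $\|\cdot\|_{q,L}$ is equivalent to the $L^q$ norm. Proposition \ref{p.apriori}, Lemma \ref{l.reg} and the Sobolev embedding give $\|u\|_{L^q}\le C\|f\|_{L^q}$. For bounded $|\lambda|$, use a fixed dilation, and replace Proposition \ref{p.apriori} by the energy estimate $\|u\|_{H^1}\le C\|f\|_{L^2}$.

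If $q<2$ is close enough to $I_d$, then $q'$ is admissible. Moreover the Helmholtz projection $\mathbb P$ is bounded on $L^{q'}$, since this holds in a neighborhood of $[\frac32,3]$ by \cite{FMM}. The estimate follows from $\int u\cdot g=\int f\cdot R(\lambda)\mathbb Pg$ for $g\in C_0^\infty(\Omega)$.
\end{proof}

\section{An obstacle which accelerates the flow}\label{s.amp}

In this section $n\ge3$ and $\gamma=\frac{n-2}2$. Let $\mathcal X$ be the space of divergence-free fields in $\dot H^1(\R^n)\subset L^{2n/(n-2)}$. We write $(u,v)=\int\nabla u:\nabla\bar v$ and $\|u\|=\|\nabla u\|_2$.

Let $K$ be a compact subset of a finite union of hyperplanes. Equalities on $K$ are meant for traces, almost everywhere for the surface measure. Let $V_K=\{\phi\in\mathcal X:\phi=0\mbox{ on }K\}$. For divergence-free $z\in H^1_{loc}$, let $B_Kz\in V_K^\perp$ be the element of $\mathcal X$ of least norm which equals $z$ on $K$. Then $U_K=e_1-B_Ke_1$ is the Stokes flow past $K$ with velocity $e_1$ at infinity.

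If $K\subset\{r\le|x|\le1\}$, the energy bound gives $|U_K(0)|\le Cr^{-\gamma}$. We show that this is nearly attained.

\begin{proposition}\label{p.amp}
For every $\nu>0$ there are arbitrarily small $r>0$ and sets $K\subset\{r\le|x|\le1\}$, each a finite union of disjoint closed flat $(n-1)$-dimensional discs, such that $|B_Ke_1(0)|\ge r^{-\gamma+\nu}$.
\end{proposition}

The obstacle is a hollow tree with thin branches. These slow the flow down so little that the pressure at the many small tips is large. We pierce the tips and the root. The flux through all the tips must then pass through the single hole at the root.

\begin{proof}
Let $\nu$ be small and $\ell=2^{-J}$, with $J\to\infty$. Constants depend on $n$ and $\nu$, but not on $J$. Write $x=(x_1,x'')=(x_1,x_2,y)$ with $y\in\R^{n-2}$, and $\varrho=|(x_1,x_2)|$.

\step1 \emph{A flat tree.} To a dyadic cube $I\subset\R^{n-2}$ of side $2^{-j}$ and center $y_I$, attach the vertex $(0,2^{-j},y_I)$. Let $S_I$ be the segment joining it to the vertex of the parent of $I$; we call $S_I$ an edge of generation $j$. For a constant $\vartheta\in(0,\frac14)$, put
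\[
\tau_I(x'')=\vartheta2^{-j}-\dist_\infty((0,x''),S_I),\qquad F_I=\{x_1=0,\ \tau_I\ge0\},
\]
where $\dist_\infty$ refers to the maximum norm. Let $F_\infty$ be the union of all $F_I$. Let $F$ be the union of those with $I\subset[0,1]^{n-2}$ and $1\le j\le J$. The root $a_0$ is the vertex of $[0,1]^{n-2}$. The tips $a_i$, $1\le i\le\ell^{2-n}$, are the vertices of its subcubes of side $\ell$.

Let $1-w$ be the Newtonian capacitary potential of $F$, so that $0\le w\le1$. Let $P_i=2\partial_1w(a_i)$, the derivative being taken from the side $x_1>0$. We claim that, for a suitable $\vartheta$,
\begin{equation}\label{e.Pi}
c\,\ell^{\nu-1}\le P_i\le C\ell^{-1}.
\end{equation}

Choose a power $\Lambda$ of $2$ with $\frac{\log2}{4\log(2\Lambda)}\ge\Lambda^{-\nu}$. Let $\mathcal A=\{\frac12<\varrho<\Lambda\}$ and $Y_t=\{\varrho=t,\ x_2\le0\}$. At points of $Y_1$, the harmonic measure of $\{\varrho=\Lambda\}$ in $\mathcal A$ is $\log2/\log(2\Lambda)$. By reflection in $x_2$, at least half of it is carried by $Y_\Lambda$.

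The set $F_\infty\cap\overline{\mathcal A}$ is periodic in $y$. As $\vartheta\downarrow0$ it decreases to a locally finite union of segments, which is polar because $n\ge3$. By Dini's theorem, its harmonic measure in $\mathcal A\setminus F_\infty$ tends to zero uniformly on $Y_1$. So we can fix $\vartheta$ such that $Y_\Lambda$ has harmonic measure at least $\Lambda^{-\nu}$ in $\mathcal A\setminus F_\infty$ at all points of $Y_1$.

Since $F_\infty$ is invariant under dyadic dilations, the maximum principle gives $\inf_{Y_t}w\ge\Lambda^{-\nu}\inf_{Y_{\Lambda t}}w$ for dyadic $t$. Also $w\ge\frac12$ for $\varrho\ge C$. Hence $w\ge c\ell^\nu$ on $Y_\ell$, and $w(a_i+\ell e_1)\ge c\ell^\nu$ by Harnack's inequality. By the Poisson representation in $\{x_1>0\}$, the quotient $w/x_1$ decreases with $x_1$. This proves the lower bound in \eqref{e.Pi}. Odd reflection gives $|\nabla^kw|\le C\ell^{-k}$, $k=1,2$, in the upper half of $B(a_i,\vartheta\ell/2)$, and hence the upper bound.

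The flow past the flat set $F$ is given by the classical formula (see \cite{Ro})
\[
U=U_F=we_1-x_1\nabla w,\qquad p=-2\partial_1w.
\]
Indeed, interior estimates give $\|x_1\nabla^2w\|_2\le C\|\nabla w\|_2\le C$, and $x_1\nabla w$ has zero trace on $\{x_1=0\}$. Moreover $\nabla\cdot U=0$ and $-\Delta U+\nabla p=-2(\Delta w)e_1$ in $\R^n$, so $(U,\phi)=2\int\nabla w\cdot\nabla\phi_1=0$ for $\phi\in V_F$. On the upper side of the interior of $F$ we have $\partial_1U=0$. Thus the traction there is a pure pressure, and $p(a_i)=-P_i$.

\step2 \emph{Thickening.} Let $\kappa=\ell^{3\nu}$ and $\tau=\kappa\max_I(\tau_I)_+$, the maximum being over the cubes used in $F$. This function is piecewise affine and $\kappa$-Lipschitz. Consider the chamber $\mathcal C=\{-\tau(x'')<x_1<0\}$ and the flow $U'=U_{\partial\mathcal C}$. By minimality, $U'=0$ in $\mathcal C$.

On a domain bounded by a Lipschitz graph, the divergence has a right inverse from $L^2$ to $\dot H_0^1$, bounded in terms of the Lipschitz constant. Consider the field equal to $U$ for $x_1>0$, to $0$ in $\mathcal C$, and to $U(x_1+\tau(x''),x'')$ for $x_1<-\tau$. Its divergence is $O(\kappa)$ in $L^2$. Correcting it in $\{x_1<-\tau\}$, we get a competitor for $U'$, so that $\|U'\|^2\le\|U\|^2+C\kappa$.

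The right inverse also provides $p'\in L^2(\R^n\setminus\mathcal C)$ such that $(U',\phi)=\int p'\nabla\cdot\phi$ for all $\phi\in\dot H^1$ vanishing in $\mathcal C$. Since $U'-U\in V_F$ is orthogonal to $U$, we obtain
\[
\|U'-U\|^2+\|p'-p\|^2_{L^2(\{x_1>0\})}\le C\kappa.
\]
For at least half of the tips, the part of these integrals over the upper half of $B(a_i,\vartheta\ell)$ is therefore at most $C\kappa\ell^{n-2}$. For these tips, regularity at a flat boundary gives $|\nabla(U'-U)|+|p'-p|\le C\kappa^{1/2}\ell^{-1}$ in the upper half of $B(a_i,\vartheta\ell/2)$.

By \eqref{e.Pi} and the pigeonhole principle, there are $P\ge c\ell^{\nu-1}$ and $\mathcal N\ge cJ^{-2}\ell^{2-n}$ of these tips with $P\le P_i\le(1+\frac1J)P$. We label them $a_1,\dots,a_{\mathcal N}$. Set
\[
h=\kappa^2\ell,\qquad r_0=\mathcal N^{1/n}h\le\kappa^2\ell^{2/n}.
\]
Let $H_i\subset F$ be the open disc with center $a_i$, of radius $h$ for $1\le i\le\mathcal N$ and of radius $r_0$ for $i=0$. For large $J$, the traction $g=p'e_1-\partial_1U'$ on the upper side satisfies
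\begin{equation}\label{e.trac}
|g+Pe_1|\le CP/J\ \mbox{ on }H_1,\dots,H_{\mathcal N},\qquad|g|\le C\le CP/J\ \mbox{ on }H_0.
\end{equation}
The last bound holds because $F$ contains a disc of fixed radius about $a_0$. For the same reason $|U'|\le C$ in a fixed upper half-ball about $a_0$.

\step3 \emph{Opening the holes.} Let $K=\partial\mathcal C\setminus\bigcup_{i=0}^{\mathcal N}H_i$, and let $\Phi(\phi)=\int_{H_0}\phi_1$ be the flux through the root. A field $\phi\in V_K$ vanishes on a flat annulus around each hole. The trace, Poincar\'e and Cauchy--Schwarz inequalities give
\begin{equation}\label{e.holes}
\sum_{i=0}^{\mathcal N}\int_{H_i}|\phi|\le C\big(r_0^{n/2}+(\mathcal Nh^n)^{1/2}\big)\|\phi\|\le Cr_0^{n/2}\|\phi\|.
\end{equation}
Integration by parts gives $(U',\phi)=\sum_{i\ge0}\int_{H_i}g\cdot\phi$. The divergence theorem in $\mathcal C$ gives $\sum_{i\ge0}\int_{H_i}\phi_1=0$. So, by \eqref{e.trac},
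\begin{equation}\label{e.func}
|(U',\phi)-P\,\Phi(\phi)|\le CJ^{-1}Pr_0^{n/2}\|\phi\|,\qquad\phi\in V_K.
\end{equation}

\step4 \emph{The norm of $\Phi$ on $V_K$ is comparable to $r_0^{n/2}$.} The upper bound is in \eqref{e.holes}. For the lower bound we construct a test field. For $1\le i\le\mathcal N$, lift the path in the tree from $a_0$ to $a_i$ to the two graphs $x_1=\pm\tau/2$. Join the two lifts by the segments parallel to $e_1$ through $a_0$ and $a_i$. This gives a closed curve $\Gamma_i$ in $\R^n\setminus K$ which crosses $H_0$ once; we orient it so that it does so upward.

Parametrize $\Gamma_i$ by arclength, put $\xi(s)=\frac14\dist(\Gamma_i(s),K)$, and take $k\in C_0^\infty(B(0,1))$ with integral $1$. Define
\[
\phi^i(x)=\int\Big(\Gamma_i'+\xi'\,\frac{x-\Gamma_i}\xi\Big)k\Big(\frac{x-\Gamma_i}\xi\Big)\frac{ds}{\xi^n},\qquad\phi=\frac1{\mathcal N}\sum_{i=1}^{\mathcal N}\phi^i.
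\]
The field $\phi^i$ is the average, for the measure $k(z)dz$, of the unit flows along the closed curves $\Gamma_i+\xi z$. These curves are homotopic to $\Gamma_i$ in $\R^n\setminus K$. Hence $\phi\in V_K$ and $\Phi(\phi)=1$.

By Minkowski's inequality, an arc of $\Gamma_i$ contributes at most $C\int\xi^{-1-n/2}ds$ to $\|\phi^i\|$. There are three kinds of arcs.
\begin{itemize}
\item On the segment through $a_0$ we have $\xi\simeq r_0+|x_1|$. It contributes $Cr_0^{-n/2}$ to $\|\phi\|$.
\item On the segments through the tips we have $\xi\simeq h+|x_1|$, and the supports are disjoint. Together they contribute $C\mathcal N^{-1/2}h^{-n/2}=Cr_0^{-n/2}$.
\item Over an edge of generation $j$ we have $\xi\simeq\kappa2^{-j}$. The fractions of the curves which use the various edges of this generation have sum $1$, and each is at most $(2^j\ell)^{2-n}/\mathcal N$. The supports have bounded overlap. So this generation contributes at most
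\[
C\kappa^{-1-n/2}2^{jn/2}(2^j\ell)^{1-n/2}\mathcal N^{-1/2}=C(2^j\ell)\,\kappa^{n/2-1}r_0^{-n/2}.
\]
\end{itemize}
Summing over $j\le J$, we get $\|\phi\|\le Cr_0^{-n/2}$, as required.

\step5 \emph{Conclusion.} We have $U_K=U'-z$, where $z\in V_K$ represents the functional $(U',\cdot)$ on $V_K$. Let $\phi^*\in V_K$ represent $\Phi$. By \eqref{e.func}, $\|z-P\phi^*\|\le CJ^{-1}Pr_0^{n/2}$. By Step 4, for large $J$,
\[
\Phi(z)=(z,\phi^*)\ge cPr_0^n,\qquad\|z\|\le CPr_0^{n/2}.
\]
So the mean of $z_1$ on $H_0$ is at least $cPr_0$. Its mean on $H_0+\theta r_0e_1$ differs from this by at most $C\theta^{1/2}Pr_0$. Fixing $\theta$ small, we find a point $x_0$ with $\dist(x_0,K)\ge\theta r_0$ and $|B_Ke_1(x_0)|\ge cPr_0-C$. Moreover
\[
P^2r_0^n=P^2\mathcal Nh^n\ge cJ^{-2}\ell^{(6n+2)\nu},\qquad\ell\ge r_0^{n/2}.
\]
Hence $|B_Ke_1(x_0)|\ge r_0^{-\gamma+C_n\nu}$ for large $J$, where $C_n$ depends only on $n$.

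By Vitali's covering theorem, countably many disjoint closed flat discs contained in $K$ cover almost all of $K$. Let $K_m$ be the union of the first $m$ of them. The spaces $V_{K_m}$ decrease to $V_K$. So $B_{K_m}e_1\to B_Ke_1$ in $\mathcal X$, and hence at $x_0$. It remains to take $m$ large, translate $x_0$ to the origin, dilate by a fixed factor and rename $\nu$.
\end{proof}

\section{Singular solutions in Lipschitz domains}\label{s.sing}

From now on $d\ge4$ and $n=d-1$, so that $\gamma=\frac{d-3}2$. Given $\rho\in(0,1)$ and $O\in SO(n)$, put
\[
\Sigma x=\rho\,O^{-1}x,\qquad\mathcal Sv(x)=\rho^\gamma\,O\,v(\Sigma x).
\]
The operator $\mathcal S$ is unitary on $\mathcal X$. Fields are now complex valued.

\subsection{A self-similar solution in $\R^{d-1}$}

\begin{lemma}\label{l.self}
Let $\nu>0$. There are $r$, $\rho<r/8$, $O$, a finite union $K\subset\{r\le|x|\le1\}$ of disjoint closed flat discs, a number $\mu$ with $|\mu|>\rho^\nu$, and a nonzero divergence-free $u\in H^1_{loc}(\R^n)$ with the following properties. We have $\mathcal Su=\mu u$, and $u=0$ on $K_\infty=\{0\}\cup\bigcup_{j\in\Z}\Sigma^jK$. Moreover $(u,\phi)=0$ for all compactly supported $\phi\in\mathcal X$ vanishing on $K_\infty$.
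\end{lemma}

\begin{proof}
Take $K$ and $r$ from Proposition \ref{p.amp}, applied with some $\nu_0<\gamma/3$. In this proof constants do not depend on $K$ or $r$, and $r$ is small. Put $\varsigma=r^{3\nu_0}$, $\rho=\varsigma r$, $B=B_K$ and $Y=V_K^\perp$. On $\mathcal X$, the operator $B$ is the orthogonal projection onto $Y$. A divergence-free cut-off and interior regularity give, for $v\in Y$,
\begin{equation}\label{e.B}
\|Bz\|\le C\|z\|_{H^1(B(0,2))},\qquad|v|+r|\nabla v|\le Cr^{-\gamma}\|v\|\quad\mbox{in }B(0,r/2).
\end{equation}
The real matrix $e\mapsto r^\gamma(Be)(0)$ has norm $t\in[r^{\nu_0},C]$. So we can choose a unit vector $e$ and a rotation $O$ such that $\mathcal EBe=-te$, where $\mathcal Ev=r^\gamma Ov(0)$.

The operators $A_j=B\mathcal S^j|_Y$ satisfy $A_0=I$ and $A_{-j}=A_j^*$. For $j\ge1$ they are compact by interior regularity, and \eqref{e.B} gives
\[
\|A_j\|\le C(\rho^j/r)^\gamma,\qquad\|A_1-\varsigma^\gamma B\mathcal E\|\le C\varsigma^{\gamma+1}.
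\]
For complex $m$ with $|m-t|\le t/2$, define
\[
\mathcal L(m)=\sum_{j\in\Z}(\varsigma^\gamma m)^{-j}A_j,\qquad\mathcal L_0(m)=I+m^{-1}B\mathcal E.
\]
Treating separately $j=1$, $j\ge2$ and $j\le-1$, we find, as $r\to0$,
\[
\|\mathcal L(m)-\mathcal L_0(m)\|\le C\big(\varsigma t^{-1}+r^\gamma t^{-2}+\varsigma^{2\gamma}\big)=o(t).
\]

The $n\times n$ matrix $\mathcal EB$ has norm $t$. Some circle $|m-t|=\theta t$, $\frac14\le\theta\le\frac12$, stays at distance $ct$ from the spectrum of $-\mathcal EB$. On this circle, by Cramer's rule, $\mathcal L_0(m)^{-1}=I-B(m+\mathcal EB)^{-1}\mathcal E$ has norm at most $C/t$. The same then holds for $\mathcal L(m)^{-1}$. If $\mathcal L$ were invertible in the whole disc, the maximum principle would give $\|\mathcal L(t)^{-1}\|\le C/t$. This is impossible, because $\mathcal L_0(t)Be=0$ implies $\|\mathcal L(t)Be\|=o(t)\|Be\|$. By the Fredholm alternative, $\mathcal L(m)v=0$ for some $m$ in the disc and some $v\ne0$.

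Set $\mu=\varsigma^\gamma m$ and $u=\sum_{j\in\Z}\mu^{-j}\mathcal S^jv$. Since $\rho^\gamma<|\mu|<1$, the terms with $j\le0$ are summable in $\mathcal X$, and the others are summable in $H^1_{loc}$ by \eqref{e.B}. Clearly $\mathcal Su=\mu u$. Since $Bu=\mathcal L(m)v=0$, the field $u$ vanishes on $K$, hence on $K_\infty$. Each term of the series has the required orthogonality.

The field $u-v$ solves the Stokes system in a full neighborhood of $K$. If $u$ were zero, $v\in\mathcal X$ would thus solve it in all of $\R^n$, and so vanish. Finally $|\mu|\ge\frac12r^{(3\gamma+1)\nu_0}>\rho^\nu$ if $\nu_0$ and $r$ are small.
\end{proof}

\subsection{Passing to a Lipschitz graph in $\R^d$}

We extend $O$ to $\R^d$ by $Oe_d=e_d$, and keep the same formulas for $\Sigma$ and $\mathcal S$. The plan is to approximate the vertical cylinder $\mathcal O_\infty=K_\infty\times\R$ by self-similar Lipschitz subgraphs, and to show that the eigenvalue $\mu$ survives.

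\begin{proof}[Proof of Theorem \ref{t.sing}]
\step1 \emph{The domains.} There is a diffeomorphism $\Psi$ of the shell $\{2\rho\le|x'|\le2\}\subset\R^n$ which is the identity near the outer sphere, equals $O$ near the inner sphere, and maps $K$ into the hyperplane $\{y_1=0\}$. To build it, interpolate between the two rotations in $\{2\rho<|x'|<r/2\}$. In $\{r/2<|x'|<2\}$, shrink each disc towards its center inside a thin neighborhood, and then carry the small discs into the hyperplane one at a time.

Extend $\Psi$ by $\Psi\circ\Sigma=\rho\Psi$ to a bi-Lipschitz map of $\R^n$. Then $\Psi(K_\infty)=\{0\}\times E$, where $E$ is closed and $\rho E=E$. With $(y_1,y'')=\Psi(x')$, define
\[
\psi_k(x')=k|y''|-k^2\dist(y'',E)-k^3|y_1|,\qquad\mathcal O_k=\{x_d\le\psi_k(x')\}.
\]
Each $\psi_k$ is Lipschitz, and $\Sigma\mathcal O_k=\mathcal O_k$. Let $Q=\{|x'|<2,\ |x_d|<2\}$ and $Q_k=Q\setminus\mathcal O_k$. We record three facts.

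(a) The set $\mathcal O_k\cap Q$ lies within distance $C/k$ of $\mathcal O_\infty$. The interior of $\mathcal O_k$ contains $\mathcal O_\infty\cap\{x_d<k|y''|\}$, and these sets exhaust $\mathcal O_\infty$ off the axis $\{x'=0\}$.

(b) A function in $H^1(Q)$, or in $H_0^1(Q)$, with zero trace on $\mathcal O_\infty$ is a limit of functions in the same space which vanish near $\mathcal O_\infty$. Indeed, we first cut off near the axis, which has zero capacity. Finitely many discs remain. We cut off near the cylinders over their rims, which also have zero capacity, and then use the zero trace on the flat pieces.

(c) The Bogovski\u\i\ and Ne\v cas constants of $Q_k$ in $L^2$ are bounded uniformly for large $k\le\infty$. Indeed, in the coordinates $(y,x_d)$ we have $\mathcal O_k=\{|y_1|\le\tau_k(y'',x_d)\}$, where $\tau_k$ is $O(1/k)$ in $W^{1,\infty}$ on $Q$. Also $\mathcal O_k$ stays away from the lateral boundary of $Q$. So the two sets $Q\cap\{\pm y_1>(\tau_k)_+\}$ are uniformly bi-Lipschitz to a half cylinder. They are thus John domains with uniform constants, and \cite{ADM} applies to each. They cover $Q_k$ up to a null set, and a fixed ball in $Q_k$ near the lateral boundary overlaps both.

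\step2 \emph{Convergence of solutions.} For $k\le\infty$, let $\mathcal H_k$ be the space of divergence-free $v\in H^1(Q)$ which vanish on $\mathcal O_k$ and satisfy $(v,\phi)=0$ for all divergence-free $\phi\in H_0^1(Q_k)$. By (c), each such $v$ has a pressure with $\|p\|_{L^2(Q_k)}\le C\|\nabla v\|_2$. Moreover
\begin{equation}\label{e.id}
\int\eta|\nabla v|^2=-\int(\nabla v-pI):(\bar v\otimes\nabla\eta),\qquad\eta\in C_0^\infty(Q).
\end{equation}

Suppose that $v_k\in\mathcal H_k$ converge weakly to $v$ in $H^1(Q)$. By (a), $v=0$ on $\mathcal O_\infty$, and the equation passes to the limit in $Q_\infty$ with an $L^2$ pressure. So $v\in\mathcal H_\infty$. By (b), \eqref{e.id} holds for $v$. The right side of \eqref{e.id} converges by Rellich's theorem, hence $v_k\to v$ strongly in $H^1_{loc}(Q)$. The same argument applies to sequences in a fixed $\mathcal H_k$.

Conversely, every $v\in\mathcal H_\infty$ is a strong limit in $H^1(Q)$ of elements of $\mathcal H_k$. By (a) and (b) there are $\tilde v_k\to v$ vanishing on $\mathcal O_k$. We cancel their total flux through $\partial Q$ by small multiples of a fixed field supported near the lateral boundary. Then we make them divergence-free using (c). Let $z_k$ be the projection of $\tilde v_k$, for the product $(\cdot,\cdot)$, onto the divergence-free fields in $H_0^1(Q_k)$. Every weak limit of $z_k$ lies in $H_0^1(Q_\infty)$, so $\|z_k\|^2=(\tilde v_k,z_k)\to0$. Thus $\tilde v_k-z_k\in\mathcal H_k$ tends to $v$.

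\step3 \emph{Convergence of eigenvalues.} Let $\mathcal P_k$ be the orthogonal projection of $H^1(Q)$ onto $\mathcal H_k$, and let $T_k=\mathcal S\mathcal P_k$. Since $\Sigma Q\Subset Q$, Step 2 shows that $T_k$ is compact on $H^1(Q)$. Its range lies in $\mathcal H_k$.

If $f_k\rightharpoonup f$ in $H^1(Q)$, the two parts of Step 2 give $\mathcal P_kf_k\rightharpoonup\mathcal P_\infty f$, and then $T_kf_k\to T_\infty f$ strongly. Therefore $\|T_k-T_\infty\|\to0$.

Let $u$ and $\mu$ be given by Lemma \ref{l.self}. The field $(u(x'),0)$ belongs to $\mathcal H_\infty$: if $\phi$ is a test field in $Q_\infty$, then $\int\phi'\,dx_d$ is a test field for $u$. Thus $\mu$ is a nonzero eigenvalue of the compact operator $T_\infty$. So, for a large finite $k$, $T_k$ has an eigenvalue $\mu_k$ with $|\mu_k|>\rho^\nu$. An eigenvector $v$ lies in $\mathcal H_k$ and satisfies $\mathcal Sv=\mu_kv$. Hence
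\[
\Big(\fint_{\rho^jQ}|v|^2\Big)^{1/2}=c\,(|\mu_k|\rho^{-\gamma})^j\ge c\,\rho^{j(\nu-\gamma)},\qquad j\ge0.
\]
This proves the theorem with $\Omega=\{x_d>\psi_k(x')\}$.
\end{proof}

\subsection{Consequences for the resolvent}

We keep this $\Omega$ and drop the index $k$. Let $\Omega'$ be either $\Omega$ or the bounded Lipschitz domain $Z_1$. We write $R(\lambda)g$ for the energy solution in $\Omega'$, and allow $\lambda=0$ if $\Omega'=Z_1$.

\begin{lemma}\label{l.runge}
For each $\lambda$ there are $g\in C^\infty_{0,\sigma}(\Omega')$ and $f\in C^\infty_{0,\sigma}(\Omega\cap Q)$ such that $v=R(\lambda)g$ satisfies $|\int\mathcal S^jv\cdot f|\ge c\rho^{j\nu}$ for infinitely many $j\ge0$.
\end{lemma}

\begin{proof}
After rescaling by a power of $\Sigma$, we may assume that $|\lambda|$ is as small as we wish, and that $\Omega'$ agrees with $\Omega$ in as large a ball as we wish. Norms are those of $H^1(Q)$. Let $\mu$ be an eigenvalue of $T$ of largest modulus, and let $\Lambda\ne0$ be a bounded functional with $\Lambda T=\mu\Lambda$.

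\step1 Let $v$ solve the homogeneous resolvent system in $\Omega\cap Q$, with $v=0$ on $\partial\Omega\cap Q$. Then $v_j=\mathcal S^jv$ solves it with parameter $\rho^{2j}\lambda$. Compare $v_j$ with the element of $\mathcal H$ having the same boundary values. This gives
\begin{equation}\label{e.rec}
\|v_{j+1}-Tv_j\|\le C\dist(v_j,\mathcal H)\le C|\lambda|\rho^{2j}\|v_j\|.
\end{equation}
In an equivalent norm we have $\|T\|\le|\mu|/\rho$, so $\|v_j\|\le C(|\mu|/\rho)^j\|v\|$. Applying $\Lambda$ and summing, we get $|\mu^{-j}\Lambda v_j-\Lambda v|\le C_0|\lambda|\|v\|$. Hence the open condition
\begin{equation}\label{e.open}
|\Lambda v|>C_0|\lambda|\|v\|
\end{equation}
implies $\|v_j\|\ge c|\mu|^j\ge c\rho^{j\nu}$.

In that case $\|v_{j+1}\|\ge\frac12|\mu|\|v_j\|$ for infinitely many $j$. By \eqref{e.rec} and the compactness of $T$, a subsequence of $v_{j+1}/\|v_j\|$ tends to a nonzero $h\in\mathcal H$. If $h$ were curl-free in $\Omega\cap Q$, it would be harmonic in $Q$ and zero on an open set, which is impossible. So $\int h\cdot f\ne0$ for some $f\in C^\infty_{0,\sigma}(\Omega\cap Q)$. It thus suffices to achieve \eqref{e.open} with $v=R(\lambda)g$, where $g$ is supported outside $\overline Q$.

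\step2 Fix $R$ with $\Omega\cap2Q\subset Z_R$, and $u_0$ with $\Lambda u_0\ne0$. For a large fixed $i$, the field $u_1=T^iu_0$ extends as a stationary solution to $Z_{3R}$, and $\Lambda u_1\ne0$. Let $\tilde v$ solve the homogeneous resolvent system in $Z_{3R}$ with the boundary values of $u_1$. Then $\|\tilde v-u_1\|=O(|\lambda|)$, so $\tilde v$ satisfies \eqref{e.open}.

It remains to show that $\tilde v$ is a limit in $H^1(Q)$ of fields $R(\lambda)g$ with $g\in C^\infty_{0,\sigma}(\Omega'\setminus\overline Q)$. Let $\Xi$ be a bounded functional on $H^1(Q)$ which annihilates all of these. By the Lax--Milgram lemma there is a solenoidal $z\in H_0^1(\Omega')$ with
\[
\Xi(\phi)=\int\lambda\,\phi\cdot z+\nabla\phi:\nabla z\qquad\mbox{for all solenoidal }\phi\in H_0^1(\Omega').
\]
Then $\int g\cdot z=0$ for all $g$ as above. So the extension of $z$ by zero is curl-free and divergence-free in the connected set $\R^d\setminus\overline Q$. It vanishes on an open subset, hence on all of it. Taking for $\phi$ the truncation $\tilde v^R$ and using the equation for $\tilde v$, we get $\Xi(\tilde v)=0$. The Hahn--Banach theorem completes the proof.
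\end{proof}

\begin{proof}[Proof of Theorem \ref{t.sharp}]
Let $d\ge4$ and $|\frac1q-\frac12|>\frac3{2d}$. Then $m=\max(q,q')>d/\gamma$, and we choose $\nu<\gamma-d/m$. With $g$, $f$, $v$ as in Lemma \ref{l.runge}, let $f_j=\rho^{j(\gamma-d)}O^{-j}f\circ\Sigma^{-j}$. For large $j$ this field belongs to $C^\infty_{0,\sigma}(\Omega'\cap\rho^jQ)$. Along a subsequence,
\[
\Big|\int g\cdot R(\lambda)f_j\Big|=\Big|\int v\cdot f_j\Big|\ge c\rho^{j\nu},\qquad\|f_j\|_{L^{m'}}=C\rho^{j(\gamma-d/m)}=o(\rho^{j\nu}).
\]
If $q=m$, this shows that $R(\lambda)g$ is not in $L^q$ near the origin. If $q=m'$, it shows that $\|R(\lambda)f_j\|_{L^q_{uloc}}/\|f_j\|_{L^q}$ is unbounded. This proves (iii), and (i) for these $q$. The remaining cases of (i) are in Appendix \ref{s.app}.

For (ii), take $\nu<\gamma$, $\Omega'=\Omega$ and $\lambda=1$. The fields $g_j=\rho^{-j\gamma}\mathcal S^jg$ are uniformly bounded, and $\rho^{2j}R(\rho^{2j})g_j=\rho^{-j\gamma}\mathcal S^jv$. By Lemma \ref{l.runge}, this sequence is unbounded in $L^1(Q)$.
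\end{proof}

Take $\lambda=0$, $\Omega'=Z_1$ and $q=\infty$ above, and subtract from $R(0)g$ the whole space Stokes potential of $g$. The result is an unbounded $H^1$ solution of the homogeneous Stokes system whose boundary values are those of a smooth field. Hence the weak maximum principle fails in some bounded Lipschitz domain in each dimension $d\ge4$.

\appendix

\section{The endpoints $4/3$ and $3/2$}\label{s.app}

We prove Theorem \ref{t.sharp}(i) for $q<\frac43$ if $d=2$, and for $q<\frac32$ if $d\ge3$. As in the bounded examples of \cite{Sh26}, the obstruction comes from the Neumann problem.

\step1 Let $d\in\{2,3\}$. We look for a conical graph domain and $f\in C^\infty_{0,\sigma}$ with $R(1)f\notin L^q(\Omega)$. Since $R(1)f\in L^2$, we may assume that $q$ is close to the endpoint. In particular $q>1$, and $3<q'<4$ if $d=3$.

There are a cone and a nonconstant Neumann harmonic function $h$ in it, homogeneous of degree $a\in(0,1-\frac d{q'})$, with $\nabla h\in L^{q'}$ away from the vertex. For $d=2$, take a sector of opening $\pi/a$ close to $2\pi$. For $d=3$, take $\{x_3>k(|x_2|-|x_1|)\}$ with $k$ large. Its spherical section consists of two symmetric lobes joined by a neck of width $O(1/k)$. Testing with $\operatorname{sgn}x_1$ times a logarithmic cut-off shows that the first positive Neumann eigenvalue $a(a+1)$ is $O(1/\log k)$. The eigenfunction lies in $W^{1,4}$, because the section is a spherical polygon with angles less than $2\pi$.

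\step2 The field $\nabla h$ belongs to $L^2_{uloc,\sigma}$, so Theorem \ref{t.res} defines $z=R(1)\nabla h$. By homogeneity, the truncations $(\nabla h)^R$ and the fields $\nabla(\eta_Rh)$ differ from $\nabla h$ by $O(R^{a-1+d/q'})=o(1)$ in $L^{q'}$, hence also in $L^2_{uloc}$. Suppose that $u=R(1)f\in L^q$ for every $f\in C^\infty_{0,\sigma}$. Then
\[
\int f\cdot z=\lim_{R\to\infty}\int f\cdot R(1)(\nabla h)^R=\lim_{R\to\infty}\int u\cdot(\nabla h)^R=\lim_{R\to\infty}\int u\cdot\nabla(\eta_Rh)=0.
\]
So the extension of $z$ by zero is harmonic in $\R^d$, and $z=0$. The pressure of $z$ is then $h$ up to a constant, which contradicts \eqref{e.growth}.

\step3 Fix $f\in C^\infty_{0,\sigma}$ with $u=R(1)f\notin L^q$, and put $f_\lambda=f(\lambda^{1/2}\cdot)$. By scaling, as $\lambda\to\infty$,
\[
\frac{\lambda\|R(\lambda)f_\lambda\|_{L^q_{uloc}}}{\|f_\lambda\|_{L^q_{uloc}}}\ge c\,\frac{\|u\|_{L^q(B(0,\lambda^{1/2}/2))}}{\|f\|_{L^q}}\longrightarrow\infty.
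\]
For $d\ge4$, take the product of the three-dimensional cone with $\R^{d-3}$, and let $f$, $u$, $p$ be independent of the new variables. This is a solution in the sense of Section \ref{s.sol}, and the same lower bound holds. \qed

\end{document}
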